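\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{condition}[theorem]{Condition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title[Many-body quantum systems and inverse problems]{Many-body quantum systems and inverse problems: Imaging with a local probe and one detector}
\author{Claude}
\date{Autonomous unpublished manuscript}

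\begin{document}

\begin{abstract}
We study $N$ interacting quantum particles on a complete Riemannian manifold. An observer applies weak one-body potentials in an arbitrarily small ball, during an arbitrarily short time, and reads one integrating detector. We prove that these data determine the number of particles, the manifold, the Hamiltonian, the full $N$-body initial state and the detector itself, provided that the particles interact inside the ball. Coulomb singularities are allowed, the detector may be anywhere, and no analyticity, genericity or controllability is assumed. The proof treats the interaction as a second integrating detector and resolves it by interference with a rapidly oscillating wave.
\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about quantum matter comes from response experiments, in which a field is applied to part of a sample and a density is recorded. For a single particle, the associated inverse problem goes back to Gel'fand, and the boundary control method shows that local data determine both the potential and the underlying geometry. For interacting particles this theory does not apply as it stands. The wave function lives on configuration space, where the observer can neither place sources nor measure. The applied fields are one-body potentials, the detector averages over all the particles, and the initial state is unknown.

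Whether a local probe nevertheless identifies an interacting system has been asked in density functional theory and in quantum system identification. The positive answers known to us concern finite-dimensional systems or real-analytic potentials; see Section~\ref{sec:physics}. In this paper we give a positive answer for particles in the continuum. It covers atoms and molecules with point nuclei, and it shows that the many-body state is determined along with the Hamiltonian. To our knowledge, it is the first solution of Gel'fand's problem for an interacting many-body system from one-body data.

\subsection{Model}
Let $(M,g)$ be a smooth, connected, complete Riemannian manifold without boundary, of dimension $n\ge2$, and let $N\geq1$. We write $X=(x_1,\dots,x_N)\in M^N$, and $d$ for the distance on $M$ and on $M^N$. The Hamiltonian is
\begin{equation*}
H=-\frac12\sum_{j=1}^N\Delta_{x_j}+V,\qquad V(X)=\sum_{j}v(x_j)+\sum_{j<l}w(x_j,x_l),
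\end{equation*}
where $v$ and $w$ are real and $w$ is symmetric. We assume the following.
\begin{itemize}
\item[(A1)] $v\in L^2_{\rm loc}(M)$, and $v$ is locally bounded outside a closed discrete set, whose points we call nuclei.
\item[(A2)] $w$ is locally bounded off the diagonal, and $\sup_{y\in M}\|w(\cdot,y)\|_{L^2(K)}<\infty$ for every compact $K\subset M$.
\item[(A3)] $H$ is bounded below and essentially self-adjoint on $C_0^\infty(M^N)$.
\end{itemize}
These hold for bounded potentials, and for Coulomb systems in $\R^3$ by \cite{Kato}.

The initial state is a nonnegative operator $\Gamma$ on $L^2(M^N)$ with trace one that commutes with permutations of the variables. This includes pure and mixed states of bosons and of fermions, with any spin variables traced out.

For a bounded operator $\alpha$ on $L^2(M^m)$ we set $\wh\alpha=\sum_J\alpha_J$. Here $J$ runs over the ordered $m$-tuples of distinct indices in $\{1,\dots,N\}$, and $\alpha_J$ acts in the variables $x_J$. Thus $\wh\alpha=0$ if $m>N$, and $\wh f=\sum_jf(x_j)$ for a function $f$ on $M$. We identify integral operators with their kernels.

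\subsection{Inverse Problem}
The probe acts in an open geodesic ball $U\subset M$. We take $U$ so small that any two of its points are joined by a unique minimizing geodesic, this geodesic lies in $U$, and $d$ is smooth on $U\times U$ off the diagonal. We assume that $w$ is also smooth there. The detector is a bounded real function $\chi\in C^\infty(M)$, whose support need not meet $U$. We call
\[
\mathcal S=(M,g,N,v,w,\Gamma,\chi)
\]
a \emph{system}.

Fix $T>0$. For a real $f\in C_0^\infty((0,T)\times U)$, let $\Gamma^f(t)$ be the evolution of $\Gamma$ under $H+\wh{f(t,\cdot)}$. The measurement is
\begin{equation}\label{measurement}
\Lambda f(t)=\tr\big(\wh\chi\,\Gamma^f(t)\big),\qquad 0<t<T.
\end{equation}
For a pure state of bosons or fermions this is $N\int\chi(x_1)|\Psi^f(t,X)|^2\,dX$. The observer knows $(U,g|_U)$ and the map $\Lambda$, and seeks to determine $\mathcal S$.

\subsection{Main Result}
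Two requirements are natural. The detector must not be constant, since a constant detector only counts the particles. Also, if $N\ge2$, the particles must interact in $U$, in the sense that the mixed derivative $d_xd_yw$ is nonzero at some pair of distinct points of $U$. These requirements form Condition~\ref{condition}. The Coulomb interaction meets the second one in every ball.

\begin{theorem}\label{main}
Let $\mathcal S_1$ and $\mathcal S_2$ be systems that share $(U,g|_U)$ and satisfy Condition~\ref{condition}. If $\Lambda_1=\Lambda_2$, then $N_1=N_2$ and there is an isometry $M_1\to M_2$ that is the identity on $U$. When the manifolds are identified by this isometry, $V_1-V_2$ is constant almost everywhere, $\Gamma_1=\Gamma_2$, and $\chi_1=\chi_2$.
\end{theorem}

An isometry of $\R^3$ that fixes a ball pointwise is the identity, so we obtain the following special case.

\begin{corollary}
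Consider electrons in $\R^3$ with $w(x,y)=|x-y|^{-1}$, and let $v$ be a bounded function plus the potential of finitely many point nuclei. For any ball $U$, any $T>0$ and any nonconstant detector, $\Lambda$ determines the number of electrons, the potential $v$ up to a constant, and the spin-traced initial state.
\end{corollary}

The interaction is essential. For independent particles only the one-particle marginal of $\Gamma$ can be recovered; see Appendix~\ref{appendix}.

The main idea comes from Lassas, Nursultanov, Oksanen and Schotland \cite{LNOS}. They study two photons, one recorded by a resolving detector and the other by an integrating detector. They polarize the measured intensity and pair a singular wave with a smooth one, and in this way recover pointwise values that the integrating detector appears to have lost \cite[Lemmas 4.1 and 4.3]{LNOS}.

Our observation is that this step can be iterated, because the equation supplies its own integrating detectors. Suppose that $m$ particles have been resolved. Their evolution depends on one further particle through an integral against the weight
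\[
y\mapsto\sum_{j\le m}\big(w(x_j,y)-w(x_j',y)\big).
\]
Interference with a fast wave resolves that particle too. After $N$ steps we have access to a compact observable. A second polarization then gives the propagator on an open subset of configuration space, where the boundary control method applies.

\subsection{Physical Considerations and Earlier Work}\label{sec:physics}
For one particle, with linear sources and phase-resolved measurements, Gel'fand's problem was solved by Belishev and Kurylev \cite{BK}; see \cite{KKL}, and \cite{HLOS} for interior data on complete manifolds. The results of \cite{LO} for disjoint source and receiver sets need a controllability or spectral hypothesis. We need none, but our probe enters the equation as a potential, so the data are different. Inverse $N$-body scattering \cite{EW} uses prescribed incoming states and their phases. The work \cite{LNOS} concerns a two-excitation model with prepared initial states, under line-of-sight conditions.

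The Runge--Gross theorem \cite{RG} states that the density determines a time-dependent potential when the density is known everywhere and the initial state is fixed. Rigorous versions are in \cite{FLLS,LLO1,LLO2}. That a subregion should suffice was proposed in \cite{ZWYMC}, on the basis of spatial analyticity of the density. This analyticity was proved in \cite{LLO1} for analytic potentials on the torus. Theorem~\ref{main} needs neither analyticity nor knowledge of the initial state. In exchange, the unknown potential is static and the response to all weak probes is used.

Identification of finite-dimensional Hamiltonians is studied in \cite{LMRT}. Access through a small subsystem is treated in \cite{BM} for certain spin networks, and in \cite{CCH} for generic members of families of lattice Hamiltonians in thermal equilibrium.

Several of our tools have antecedents. Expansion in the probe is nonlinear response theory, and is related to the higher order linearization of \cite{KLU}. The two pulses in Lemma~\ref{l:echo} form a grating echo \cite{MKWH}. Transport by rapidly oscillating phases is used for quantum control in \cite{BP}. Lemma~\ref{l:commutator} is the BBGKY hierarchy in dual form, and Corollary~\ref{c:RS} is the Reeh--Schlieder argument. We prove uniqueness only and make no claim about stability.

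\section{Direct problem}

In this section we consider one system. Inner products are antilinear in the first argument, and $A(t)=e^{itH}Ae^{-itH}$. For a bounded operator $A$, functions $f_1,\dots,f_p\in C_0^\infty(U;\C)$ and times $0\le t_1\le\dots\le t_p\le t$, we define the response function
\begin{equation}\label{response}
\mathcal R(A)=\tr\Big(\Gamma\,\big[\cdots\big[A(t),\wh f_p(t_p)\big],\dots,\wh f_1(t_1)\big]\Big).
\end{equation}
For $p=0$ this means $\tr(\Gamma A(t))$.

\begin{lemma}\label{l:dyson}
The map $\Lambda$ determines $\mathcal R(\wh\chi)$ whenever $t<T$.
\end{lemma}

\begin{proof}
The perturbation is bounded, so the Dyson series converges. Its term of order $p$ in $\Lambda f(t)$ is $(-i)^p$ times the integral of $\mathcal R(\wh\chi)$, with $f_j=f(t_j,\cdot)$, over $0<t_1<\dots<t_p<t$. Take $f=\sum_j\epsilon_j\eta_j(t)f_j(x)$, with $f_j$ real and $\eta_j$ concentrated near distinct times $t_j$. Apply $\partial_{\epsilon_1}\cdots\partial_{\epsilon_p}$ at $\epsilon=0$, and let each $\eta_j$ tend to a delta function. The remaining cases follow since \eqref{response} is continuous in the times and linear in each $f_j$.
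\end{proof}

\begin{lemma}\label{l:commutator}
Let $\omega\subset M^m$ be open and $\alpha\in C_0^\infty(\omega\times\omega)$. Then
\begin{equation*}
\wh\alpha(s)-\wh\alpha=i\int_0^sB(t)\,dt,\qquad B=\wh\beta+\wh L,
\end{equation*}
where $\beta$ has a square integrable kernel supported in $\omega\times\omega$. The operator $L$ on $L^2(M^{m+1})=L^2(M;L^2(M^m))$ is multiplication by the bounded operator-valued function $L(y)$ with kernel
\begin{equation}\label{L}
\alpha(X,X')\sum_{j\le m}\big(w(x_j,y)-w(x_j',y)\big).
\end{equation}
\end{lemma}

\begin{proof}
The operator $\wh\alpha$ preserves $C_0^\infty(M^N)$, and we compute $[H,\alpha_J]$ on that space. The terms of $H$ that involve only $x_J$ give $\beta_J$. Those that do not involve $x_J$ commute with $\alpha_J$. The interaction of $x_J$ with another variable $y$ gives \eqref{L}, whose Hilbert--Schmidt norm is bounded in $y$ by (A2). Thus $[H,\wh\alpha]=B$ is bounded. By (A3) this identity extends to the domain of $H$, and the claim follows.
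\end{proof}

We use Tataru's unique continuation theorem in the following form \cite{Ta}; see also \cite{KKL} and \cite[Section 6]{LL}. On a Riemannian manifold, let $u\in H^1_{\rm loc}$ solve $(\partial_t^2-\Delta+q)u=0$, with $q\in L^\infty_{\rm loc}$ independent of $t$. If $u$ vanishes on $(-r,r)\times\Omega$, with $\Omega$ open, then it vanishes where $|t|+d(\cdot,\Omega)<r$.

Choose $c$ so that $P=2(H+c)\ge0$, and set $C(t)=\cos(t\sqrt P)$. For $\Omega\subset M^N$, write $\Omega_r=\{X:d(X,\Omega)<r\}$. Let $\mathcal N\subset M^N$ be the set where two particles coincide or a particle is at a nucleus.

\begin{lemma}\label{l:influence}
Let $\Omega\subset M^N$ be open and nonempty, and let $r>0$. A function $\Psi\in L^2(M^N)$ vanishes on $\Omega_r$ if and only if $C(t)\Psi$ vanishes on $\Omega$ for all $|t|<r$.
\end{lemma}

\begin{proof}
Let $\psi$ be real, bounded and $\kappa$-Lipschitz. Integration by parts and $P\ge0$ give $\operatorname{Re}\langle Pu,e^{2\psi}u\rangle\ge-\kappa^2\|e^\psi u\|^2$, first for smooth $\psi$ and $u\in C_0^\infty$, and then in general by approximation and (A3). Hence $\|e^\psi e^{-tP}u\|\le e^{\kappa^2t}\|e^\psi u\|$. Optimizing in $\psi$, we get
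\[
|\langle e^{-tP}u_1,u_2\rangle|\le e^{-r^2/4t}\|u_1\|\|u_2\|
\]
when the supports of $u_1$ and $u_2$ are at distance at least $r$. By \cite[Theorem 2]{Si}, this bound is equivalent to the unit propagation speed of $C(t)$. This proves the ``only if'' part.

Conversely, mollify $C(t)\Psi$ in $t$ on the scale $\epsilon$. The result $u_\epsilon$ is smooth in $t$ with values in the domain of $H$, and it vanishes on $(-r+\epsilon,r-\epsilon)\times\Omega$. On $M^N\setminus\mathcal N$ the potential is locally bounded, so $u_\epsilon$ is an $H^2_{\rm loc}$ solution of the wave equation there. The set $\mathcal N$ is a locally finite union of submanifolds of codimension $n\ge2$. Therefore it has measure zero, and removing it does not change distances. Tataru's theorem gives $u_\epsilon(0)=0$ on $\Omega_{r-\epsilon}$. Now let $\epsilon\to0$.
\end{proof}

\begin{corollary}\label{c:RS}
If $e^{-itH}\Psi$ vanishes on a nonempty open set $\Omega$ for all $t$ in an open interval, then $\Psi=0$.
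\end{corollary}

\begin{proof}
Let $\Xi\in L^2(\Omega)$. Since $H$ is bounded below, $\langle\Xi,e^{-itH}\Psi\rangle$ is holomorphic in the lower half-plane and continuous up to the real axis. Hence it vanishes identically, and so does the spectral measure of the pair $\Xi,\Psi$. Thus $C(t)\Psi=0$ on $\Omega$ for all $t$, and Lemma~\ref{l:influence} applies.
\end{proof}

\subsection{Symmetry sectors}
For an irreducible unitary representation $\mu$ of the symmetric group $S_N$ on $\C^{m_\mu}$, let $\cH^\mu$ be the space of equivariant functions in $L^2(M^N;\C^{m_\mu})$. An operator $A$ that commutes with permutations acts componentwise on $\cH^\mu$; we call this action $A^\mu$. There is a standard decomposition
\[
L^2(M^N)\cong\bigoplus_\mu\cH^\mu\otimes\C^{m_\mu},
\]
in which these operators are exactly those of the form $\bigoplus_\mu A^\mu\otimes I$.

For a permutation invariant open set $\Omega$, let $\cH^\mu(\Omega)$ consist of the elements of $\cH^\mu$ that vanish outside $\Omega$. We put $\fh^\mu=\cH^\mu(U^N)$. If the images of an open set $\omega$ under permutations are disjoint, then restriction to $\omega$ identifies $\cH^\mu(S_N\omega)$ with $L^2(\omega;\C^{m_\mu})$. In particular, $\cH^\mu(\Omega)\ne0$ when $\Omega\neq\varnothing$.

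Taking orthogonal complements in Lemma~\ref{l:influence} and Corollary~\ref{c:RS}, we obtain, for any open interval $I$,
\begin{align}
\cH^\mu(\Omega_r)&=\overline{\operatorname{span}}\,\{C(t)\eta:\ \eta\in\cH^\mu(\Omega),\ |t|<r\},\label{control}\\
\cH^\mu&=\overline{\operatorname{span}}\,\{e^{itH}\eta:\ \eta\in\fh^\mu,\ t\in I\}.\label{cyclic}
\end{align}

\section{Microlocal analysis}

In this section we compute the response to two rapidly oscillating pulses. Fix $z\in U$ and $r>0$. The function $\varphi=d(z,\cdot)$ is smooth on $U\setminus\{z\}$ and satisfies $|\nabla\varphi|=1$. Let $\theta^s$ be the local flow of $\nabla\varphi$ in $U\setminus\{z\}$. Its trajectories are the geodesics issuing from $z$. For $u$ supported where the flow is defined, set
\[
\cT^su=(\operatorname{Jac}\theta^{-s})^{1/2}\,u\circ\theta^{-s}.
\]
This map preserves the $L^2$ norm, and
\begin{equation}\label{transport}
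\partial_s\cT^su=-\big(\nabla\varphi\cdot\nabla+\tfrac12\Delta\varphi\big)\cT^su.
\end{equation}
We let $\lambda\to\infty$ through multiples of $4\pi/r^2$, and write
\[
E=e^{i\lambda r\varphi},\qquad W=e^{-iH/\lambda}.
\]
Below, a subscript $j$ on a function or a one-body operator means that it acts in $x_j$. The letter $\sigma$ denotes $1$ or $-1$, and $\approx$ means that the difference tends to zero in $L^2$.

We have $W\to I$ strongly. Since $d\varphi\ne0$, the Riemann--Lebesgue lemma gives
\begin{equation}\label{RL}
E_j^\sigma\to0,\qquad E_j\overline{E_l}\to0\quad(j\ne l)
\end{equation}
weakly, as multiplication operators on the sets where they are defined.

\begin{lemma}\label{l:wkb}
Let $Q\subset U\setminus\{z\}$ be compact, with $\theta^{\sigma s}$ defined on $Q$ for $0\le s\le r$. If $\Psi\in L^2(M^N)$ vanishes for $x_j\notin Q$, then $WE_j^\sigma\Psi\approx E_j^\sigma\cT_j^{\sigma r}\Psi$.
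\end{lemma}

\begin{proof}
After enlarging $Q$ slightly, we may assume by density that $\Psi\in C_0^\infty$. For $0\le t\le1/\lambda$, set $u(t)=e^{-it\lambda^2r^2/2}E_j^\sigma\cT_j^{\sigma\lambda rt}\Psi$. By $|\nabla\varphi|=1$ and \eqref{transport}, the terms of order $\lambda^2$ and $\lambda$ in $(i\partial_t-H)u$ cancel, and
\[
(i\partial_t-H)u=-e^{-it\lambda^2r^2/2}E_j^\sigma H\cT_j^{\sigma\lambda rt}\Psi.
\]
This is bounded in $L^2$ because $V\in L^2_{\rm loc}$. Duhamel's formula gives $Wu(0)\approx u(1/\lambda)$, and $e^{-i\lambda r^2/2}=1$.
\end{proof}

To reach a distant detector, we follow the fast particle after it leaves $U$.

\begin{lemma}\label{l:flight}
Let $\ell>0$, and let $Q'\subset U\setminus\{z\}$ be compact. Suppose that the geodesics $\gamma_y(s)=\exp_y(\sigma sr\nabla\varphi(y))$, for $y\in Q'$ and $0\le s\le\ell$, avoid the nuclei. If $\Psi$ vanishes for $x_j\notin Q'$, then
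\[
\wh\chi(\ell/\lambda)E_j^\sigma\Psi\approx E_j^\sigma\widetilde\chi\Psi,\qquad
\widetilde\chi(X)=\chi(\gamma_{x_j}(\ell))+\sum_{l\ne j}\chi(x_l).
\]
\end{lemma}

\begin{proof}
Let $W_\ell=e^{-i\ell H/\lambda}$. It suffices to show that $\wh\chi W_\ell E_j^\sigma\Psi\approx W_\ell E_j^\sigma\widetilde\chi\Psi$. We may enlarge $Q'$ slightly and take $j=1$ and $\Psi=\psi\otimes\Psi'$, with both factors in $C_0^\infty$. Choose $\vartheta\in C_0^\infty(M)$ equal to one near the geodesics and to zero near the nuclei. Embed a neighbourhood of $\supp\vartheta$ isometrically in a closed manifold, and on that manifold put $u_\psi(s)=e^{is\Delta/(2\lambda)}E^\sigma\psi$.

We apply Egorov's theorem \cite[Chapter 15]{Zw}, with semiclassical parameter $1/\lambda$, to the Lagrangian state $E^\sigma\psi$. For a semiclassical differential operator $A$ with principal symbol $p$, it gives
\begin{equation}\label{egorov}
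Au_\psi(s)=u_{p_s\psi}(s)+O_{L^2}(\lambda^{-1}),\qquad p_s(y)=p(\gamma_y(s),\dot\gamma_y(s)),
\end{equation}
uniformly for $0\le s\le\ell$. Taking $A=\lambda^{-1}[\Delta,\vartheta]$, we see that $[\Delta,\vartheta]u_\psi(s)$ is bounded in $L^2$. Together with the boundedness of $v\vartheta$ and with (A2), this shows that $(i\partial_t-H)(\vartheta u_\psi(\lambda t)\otimes\Psi')$ is bounded in $L^2$. Hence
\begin{equation}\label{flight}
W_\ell E_1^\sigma(\psi\otimes\Psi')\approx\vartheta u_\psi(\ell)\otimes\Psi'.
\end{equation}
Multiply by $\wh\chi$, and use \eqref{egorov} with $A$ a smooth function equal to $\chi$ on $\supp\vartheta$. Applying \eqref{flight} to each resulting term gives the claim.
\end{proof}

Next let $Q\subset U\setminus\{z\}$ be compact, with $\theta^s$ defined on $Q$ for $0\le s\le r$, and put $Q'=\theta^r(Q)$. Let $a$ and $b$ be smooth real functions supported in $Q$ and $Q'$, respectively, with $b=1$ on $\theta^r(\supp a)$. The two pulses are
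\begin{equation}\label{pulses}
F=\wh{aE},\qquad G=\wh{b\overline E}.
\end{equation}
By Lemma~\ref{l:wkb}, $GWF\Psi\approx\sum_{j,l}\overline{E_l}E_jb_l\cT_j^ra_j\Psi$. Therefore \eqref{RL} gives
\begin{equation}\label{GWF}
GWF\to\wh{\cT^ra}\quad\text{weakly}.
\end{equation}

The following lemma is the main result of this section. It isolates the interference between a wave that has been made fast and a wave that has stayed slow.

\begin{lemma}\label{l:echo}
Assume in addition that $\theta^{-r}$ is defined on $Q$ and that $\theta^{-r}(Q)\cap Q'=\varnothing$. Let $B_\lambda$ be uniformly bounded operators with $B_\lambda\to B$ and $B_\lambda^*\to B^*$ strongly. Suppose that, for all $j$ and $\sigma$,
\[
B_\lambda E_j^\sigma\Psi\approx E_j^\sigma B_j^\sigma\Psi\qquad\text{if $\Psi$ vanishes for $x_j\notin Q'$},
\]
where $B_j^\sigma$ is a bounded operator on the space of such $\Psi$, independent of $\lambda$, that commutes with bounded functions of $x_j$. Then
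\begin{equation}\label{echo}
\big[W^*[B_\lambda,G]W,F\big]\to\sum_j(B-B_j^{+1})\cT_j^ra_j\quad\text{weakly}.
\end{equation}
\end{lemma}

\begin{proof}
The matrix element of the left side between $\Xi$ and $\Psi$ is
\begin{multline*}
\langle B_\lambda^*W\Xi,GWF\Psi\rangle-\langle G^*W\Xi,B_\lambda WF\Psi\rangle\\
-\langle WF^*\Xi,B_\lambda GW\Psi\rangle+\langle G^*WF^*\Xi,B_\lambda W\Psi\rangle.
\end{multline*}
By \eqref{GWF}, the first term tends to $\sum_j\langle\Xi,B\cT_j^ra_j\Psi\rangle$. For the others, Lemma~\ref{l:wkb} and the hypothesis give
\begin{align*}
G^*W\Xi&\approx\sum_lE_lb_l\Xi, & B_\lambda WF\Psi&\approx\sum_jE_jB_j^{+1}\cT_j^ra_j\Psi,\\
WF^*\Xi&\approx\sum_j\overline{E_j}\cT_j^{-r}a_j\Xi, & B_\lambda GW\Psi&\approx\sum_l\overline{E_l}B_l^{-1}b_l\Psi.
\end{align*}
Here the superscripts $\pm1$ on $B_j$ are the values of $\sigma$. In each of the last three terms, the contributions with $j\ne l$ tend to zero by \eqref{RL}. Those with $j=l$ in the second inner product sum to $\sum_j\langle\Xi,B_j^{+1}\cT_j^ra_j\Psi\rangle$. In the third and fourth they vanish, because $\theta^{-r}(Q)$ and $Q'$ are disjoint.
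\end{proof}

Finally, we vary $z$ and $r$ to obtain operators with smooth kernels. We indicate the dependence on $z$ by a subscript.

\begin{lemma}\label{l:average}
Let $y_0,y_0',z_0\in U$ be distinct points lying in this order on a geodesic segment in $U$, and let $r_0=d(y_0,y_0')$. Let $\Sigma$ be a small hypersurface through $z_0$, transversal to the segment. If a real $k\in C_0^\infty(U\times U)$ is supported close enough to $(y_0,y_0')$, then
\[
k=\int_\Sigma\int\cT_z^r\,a_{z,r}\,dr\,dz,
\]
where $a_{z,r}(y')$ is real, smooth in $(z,r,y')$, and supported close to $(z_0,r_0,y_0')$. More generally, if $h(y,y')$ is a continuous scalar or operator-valued function, then
\[
\int_\Sigma\int h(y,\theta_z^{-r}y)\,\cT_z^r\,a_{z,r}\,dr\,dz
\]
has the kernel $h(y,y')k(y,y')$.
\end{lemma}

\begin{proof}
The map $(z,r,y')\mapsto(y,y')=(\theta_z^r(y'),y')$ is a diffeomorphism near $(z_0,r_0,y_0')$. Indeed, its inverse is given by $r=d(y,y')$ and by the intersection $z$ of $\Sigma$ with the geodesic through $y$ and $y'$. We have
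\[
\langle u',\cT_z^ra\,u\rangle=\int\overline{u'(\theta_z^ry')}\,(\operatorname{Jac}\theta_z^r)^{1/2}a(y')u(y')\,dy'.
\]
Integrate in $(z,r)$, change variables, and absorb the Jacobians in $a_{z,r}$.
\end{proof}

\section{Inverse problem}

We now state the assumption of Theorem~\ref{main} formally.

\begin{condition}\label{condition}
The detector $\chi$ is not constant. Moreover, if $N\ge2$, there are distinct points $p,q\in U$ with $d_xd_yw(p,q)\ne0$.
\end{condition}

Throughout this section, $\mathcal S_1$ and $\mathcal S_2$ share $(U,g|_U)$ and satisfy $\Lambda_1=\Lambda_2$. We label them so that $N:=N_1\ge N_2$. From now on, Condition~\ref{condition} is needed only for $\mathcal S_1$.

We work with pairs $A=(A_1,A_2)$, where $A_i$ is a bounded operator on $L^2(M_i^{N_i})$. Algebraic operations, limits and time evolution are taken in each component. Thus $\wh\chi=(\wh\chi_1,\wh\chi_2)$, while an operator $\alpha$ on $L^2(U^m)$ defines a pair $\wh\alpha$.

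For $0<\tau\le T$, let $\cO_\tau$ be the space of pairs such that $\mathcal R(A_1)=\mathcal R(A_2)$ for all $p$, all functions and all times in \eqref{response} with $t<\tau$. These are the observables on which the two systems are known to agree. Let $\cK_\tau\subset\cO_\tau$ consist of the pairs of compact operators.

\begin{lemma}\label{l:O}
We have $\wh\chi\in\cO_T$ and $\cO_\tau=\bigcap_{\tau'<\tau}\cO_{\tau'}$. The space $\cO_\tau$ is closed under adjoints, bounded weak limits and weak integrals. If $A\in\cO_\tau$, $f\in C_0^\infty(U;\C)$ and $0\le s<\tau$, then $[A,\wh f\,]\in\cO_\tau$ and $A(s)\in\cO_{\tau-s}$.
\end{lemma}

\begin{proof}
The first claim is Lemma~\ref{l:dyson}. Each functional \eqref{response} is the trace of $A$ against a trace class operator, which gives closure under limits and integrals. Taking the adjoint of $A$ and conjugating each $f_j$ conjugates \eqref{response} up to sign. Commuting with $\wh f$ amounts to adding the time $t_{p+1}=t$. Replacing $A$ by $A(s)$ amounts to replacing $t$ by $t+s$.
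\end{proof}

In particular, if $B_\lambda\in\cO_{T-O(1/\lambda)}$ satisfies the hypotheses of Lemma~\ref{l:echo} in both components, then the limit in \eqref{echo} belongs to $\cO_T$. We use this to resolve the particles one at a time.

\begin{proposition}\label{p:hierarchy}
There are disjoint balls $D_1,\dots,D_N\subset U$ and a pair of kernels $\alpha=(\alpha^{(1)},\alpha^{(2)})$ in $C_0^\infty(\omega\times\omega)$, where $\omega=D_1\times\dots\times D_N$, such that $\alpha^{(1)}\ne0$ and $\wh\alpha\in\cK_T$. If $\chi_2=0$, then $\alpha^{(2)}=0$.
\end{proposition}

\begin{proof}
We first choose the balls. Let $p,q$ be as in Condition~\ref{condition}. By the Hopf--Rinow theorem, there is $\xi\in T_pM_1$ with $\chi_1(\exp_p\xi)\ne\chi_1(p)$. This is an open condition on $(p,\xi)\in TU$. We perturb $(p,\xi)$ so that also $\xi\cdot d_xd_yw_1(p,q)\ne0$, and so that the geodesic $\exp_p(s\xi)$, $|s|\le1$, avoids the nuclei in both $M_1$ and $M_2$. The latter is possible because the vectors whose geodesic meets a given point form a set of dimension at most $n+1<2n$.

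Put $p_1=p$. Choose distinct points $p_2,\dots,p_N$ near $q$ with $\xi\cdot d_xd_yw_1(p_1,p_j)\ne0$, and choose disjoint balls $D_j\subset U$ centered at $p_j$. If $N=1$, everything involving $q$ is omitted.

Let $\omega_m=D_1\times\dots\times D_m$. We construct points $p_m'\in D_m$ and pairs $\alpha_m$ of kernels in $C_0^\infty(\omega_m\times\omega_m)$ with the following properties.
\begin{itemize}
\item[(i)] $\wh\alpha_m\in\cO_T$.
\item[(ii)] $\alpha_m^{(1)}(p_1,\dots,p_m;p_1',\dots,p_m')\ne0$.
\item[(iii)] The function $h_m=\sum_{j\le m}\big(w_1(p_j,\cdot)-w_1(p_j',\cdot)\big)$ has nonzero gradient at $p_{m+1},\dots,p_N$.
\end{itemize}

For $m=1$, take $\ell$ large and set $p_1'=\exp_{p_1}(-\xi/\ell)$ and $z_0=\exp_{p_1}(-3\xi/\ell)$. Then (iii) holds by Taylor's formula. Let $(z,r)$ be close to $(z_0,|\xi|/\ell)$, and let $Q$ be a small closed ball around $p_1'$. By Lemma~\ref{l:flight}, we may apply Lemma~\ref{l:echo} to $B_\lambda=\wh\chi(\ell/\lambda)$. It shows that $\cO_T$ contains the pair obtained from the one-body operators
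\[
\big(\chi_i(y)-\chi_i(\exp_y(\ell r\nabla\varphi(y)))\big)\cT^ra,\qquad i=1,2,
\]
where $\exp$ is taken in $M_i$. If $y=\theta^r(y')$, then $r\nabla\varphi(y)=-\exp_y^{-1}y'$. Hence Lemma~\ref{l:average} gives (i) for
\begin{equation}\label{alpha1}
\alpha_1^{(i)}(y,y')=\big(\chi_i(y)-\chi_i(\exp_y(-\ell\exp_y^{-1}y'))\big)k(y,y'),
\end{equation}
where $k$ is supported near $(p_1,p_1')$ and equals one at that point. Property (ii) holds by the choice of $\xi$.

Suppose that $\alpha_m$ has been constructed and $m<N$. Let $B=\wh\beta+\wh L$ be the pair given by Lemma~\ref{l:commutator}. It is the strong limit of the bounded family $(\wh\alpha_m(s)-\wh\alpha_m)/(is)$ as $s\downarrow0$, so $B\in\cO_T$.

Write $D=D_{m+1}$. The operator $B$ commutes with every bounded function of $x_j$ supported in $D$. Indeed, $D$ is disjoint from $D_1,\dots,D_m$, so the product of such a function with $\beta_J$ or $L_J(x_l)$, in either order, vanishes when $j\in J$. The remaining terms act in $x_j$ by multiplication or not at all.

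For a small $\epsilon>0$, set
\[
p_{m+1}'=\exp_{p_{m+1}}(-\epsilon\nabla h_m),\qquad z_0=\exp_{p_{m+1}}(-3\epsilon\nabla h_m).
\]
Let $(z,r)$ be close to $(z_0,\epsilon|\nabla h_m(p_{m+1})|)$, and let $Q$ be a small closed ball around $p_{m+1}'$. Then $\theta^s(Q)\subset D\setminus\{z\}$ for $-r\le s\le2r$. Put $B_j^\sigma=\cT_j^{-\sigma r}B\cT_j^{\sigma r}$. If $\Psi$ vanishes for $x_j\notin Q'$, two applications of Lemma~\ref{l:wkb} give
\[
BWE_j^\sigma\Psi\approx E_j^\sigma B\cT_j^{\sigma r}\Psi=E_j^\sigma\cT_j^{\sigma r}B_j^\sigma\Psi\approx WE_j^\sigma B_j^\sigma\Psi.
\]
So Lemma~\ref{l:echo} applies to $B_\lambda=W^*BW$. On such $\Psi$, the terms of $B$ with $j\in J$ vanish, and the terms that do not involve $x_j$ cancel in $B-B_j^{+1}$. Therefore
\[
B-B_j^{+1}=\sum_{J\not\ni j}\big(L_J(x_j)-L_J(\theta^rx_j)\big).
\]
The limit in \eqref{echo} thus comes from the $(m+1)$-body operator $(L(y)-L(\theta^ry))\cT^ra$, in which $\cT^ra$ acts in the last variable $y$.

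If $y=\theta^r(y')$, then $\theta^r(y)$ is the point $y''=\exp_y(-\exp_y^{-1}y')$. By Lemma~\ref{l:average} and \eqref{L}, we obtain (i) for the kernels
\begin{multline*}
\alpha_{m+1}^{(i)}(X,y;X',y')=\alpha_m^{(i)}(X,X')\,k(y,y')\\
\times\sum_{j\le m}\big(w_i(x_j,y)-w_i(x_j',y)-w_i(x_j,y'')+w_i(x_j',y'')\big),
\end{multline*}
where $k$ is supported near $(p_{m+1},p_{m+1}')$ and equals one at that point. These kernels are smooth because $y,y''\in D$. At the chosen points and for $i=1$, the sum equals
\[
h_m(p_{m+1})-h_m\big(\exp_{p_{m+1}}(\epsilon\nabla h_m)\big),
\]
which is nonzero for small $\epsilon$. This gives (ii). Property (iii) persists for small $\epsilon$, since $h_{m+1}-h_m\to0$ in $C^1$ near the remaining points.

Take $\alpha=\alpha_N$. Both components of $\wh\alpha$ are compact, since $N\ge N_1,N_2$. The last claim follows from \eqref{alpha1}.
\end{proof}

The data involve only commutators. For compact observables, a polarization argument separates left and right multiplication.

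\begin{lemma}\label{l:polarization}
Let $K\in\cK_\tau$, and let $R$ be a compact operator on $L^2(U^m)$. Then $K\wh R$ and $\wh RK$ belong to $\cK_\tau$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the set of pairs $Y$ such that $\cK_\tau Y\subset\cK_\tau$ for all $\tau$. This is a norm closed algebra. Since $\cK_\tau$ is closed under adjoints, it suffices to prove that $\wh R\in\mathcal A$.

Let $f\in C_0^\infty(U;\C)$. Choose $h\in C_0^\infty(U)$ equal to one on $\supp f$, and $z\in U\setminus\supp h$. Put $F_0=\wh{fE}$ and $G_0=\wh{h\overline E}$. By \eqref{RL}, $F_0\to0$, $G_0\to0$ and $F_0G_0=G_0F_0\to\wh f$ weakly. As $K$ is compact, $KF_0\to0$ and $KG_0\to0$ strongly. Therefore
\[
[[K,F_0],G_0]=KF_0G_0+G_0F_0K-F_0KG_0-G_0KF_0\to K\wh f+\wh fK
\]
weakly. Both this limit and $[K,\wh f\,]$ lie in $\cK_\tau$, so $\wh f\in\mathcal A$.

Now let $F$ and $G$ be as in \eqref{pulses}. By the previous step and Lemma~\ref{l:O}, we have $W^*KGWF\in\cK_{\tau-1/\lambda}$. By \eqref{GWF} and compactness, this converges strongly to $K\wh{\cT^ra}$. Hence $\wh{\cT^ra}\in\mathcal A$.

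Lemma~\ref{l:average} then gives $\wh k\in\mathcal A$ for smooth kernels $k$ supported near any point of $U\times U$ off the diagonal. Such kernels span a dense subspace of $L^2(U\times U)$, so $\wh k\in\mathcal A$ for all compact $k$ on $L^2(U)$. Finally, for any number of particles,
\[
(k_1\otimes\dots\otimes k_m)^\wedge\;\wh k=(k_1\otimes\dots\otimes k_m\otimes k)^\wedge+\sum_{j\le m}(k_1\otimes\dots\otimes k_jk\otimes\dots\otimes k_m)^\wedge .
\]
Induction on $m$ and norm closure complete the proof.
\end{proof}

Next we recover the propagator in $U^N$. If $N_2=N$, we regard $\fh^\mu$ as a subspace of both $\cH_1^\mu$ and $\cH_2^\mu$, and write $\Pi$ for the orthogonal projection onto it. A finite rank operator on $\fh^\mu$, extended by zero to its complement and to the other sectors, defines a permutation invariant compact operator $R$ on $L^2(U^N)$. The components of $\wh R$ are $N!\,R$, except that the second is zero if $N_2<N$. So Lemma~\ref{l:polarization} allows us to multiply by such operators.

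\begin{lemma}\label{l:propagator}
We have $N_2=N$ and $\chi_2\ne0$. There is $c_0\ne0$ such that
\begin{equation}\label{rankone}
(S,c_0S)\in\cK_T\quad\text{for every $\mu$ and every finite rank operator $S$ on $\fh^\mu$.}
\end{equation}
Moreover, fix $\mu$ with $\Gamma_1^\mu\ne0$. After a constant is added to $v_2$, there is a unitary operator $\cU:\cH_1^\mu\to\cH_2^\mu$ that is the identity on $\fh^\mu$ and satisfies $\cU H_1=H_2\,\cU$.
\end{lemma}

\begin{proof}
Take $\alpha$ from Proposition~\ref{p:hierarchy}, and choose $u,u'\in L^2(\omega)$ with $\langle u,\alpha^{(1)}u'\rangle=1$. Let $c_0=\langle u,\alpha^{(2)}u'\rangle$ if $N_2=N$, and let $c_0=0$ otherwise.

On $\cH^\mu(S_N\omega)\cong L^2(\omega;\C^{m_\mu})$, the operator $\wh\alpha^{(i)}$ acts as $\alpha^{(i)}$ on each component. Hence in every sector there are $\xi,\xi'\in\fh^\mu$ such that $\langle\xi,\wh\alpha\xi'\rangle=(1,c_0)$. Multiplying $\wh\alpha$ by $|\eta\rangle\langle\xi|$ on the left and by $|\xi'\rangle\langle\eta'|$ on the right, we obtain \eqref{rankone}. If $N_2<N$, the second component there is understood to be zero.

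Fix $\mu$ with $\Gamma_1^\mu\ne0$, and put $\Gamma_{i,s}=e^{-isH_i}\Gamma_i^\mu e^{isH_i}$. By \eqref{cyclic}, there are $s\in(0,T/2)$ and $\zeta\in\fh^\mu$ with $\langle\zeta,\Gamma_{1,s}\zeta\rangle>0$. Applying \eqref{rankone} to $|\zeta\rangle\langle\zeta|$ shows that $c_0\neq0$. Hence $N_2=N$ and $\chi_2\ne0$, and
\begin{equation}\label{nonzero}
\langle\zeta,\Gamma_{1,s}\zeta\rangle=c_0\langle\zeta,\Gamma_{2,s}\zeta\rangle\ne0.
\end{equation}

Let $Z_i(t)=\Pi e^{-itH_i}\Pi$, and let $\xi,\xi',\eta,\eta'\in\fh^\mu$ now be arbitrary. Take the pair \eqref{rankone} with $S=|\eta\rangle\langle\eta'|$ and evolve it for a time $0\le t<T/2$. Then multiply by $|\zeta\rangle\langle\xi|$ on the left and by $|\xi'\rangle\langle\zeta|$ on the right. The result lies in $\cK_{T-t}$, and its components are multiples of $|\zeta\rangle\langle\zeta|$. Comparing their expectations at time $s$ and dividing by \eqref{nonzero}, we get
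\begin{equation}\label{product}
\overline{\langle\eta,Z_1(t)\xi\rangle}\,\langle\eta',Z_1(t)\xi'\rangle=\overline{\langle\eta,Z_2(t)\xi\rangle}\,\langle\eta',Z_2(t)\xi'\rangle .
\end{equation}

Fix a unit vector $\eta\in\fh^\mu$ that is smooth and compactly supported in $U^N$. Then $H_i\eta\in\fh^\mu$. For small $t\ge0$, the quotient $\nu(t)=\langle\eta,Z_1(t)\eta\rangle/\langle\eta,Z_2(t)\eta\rangle$ is continuously differentiable, and \eqref{product} gives $|\nu|=1$ and $Z_1=\nu Z_2$. Differentiating $Z_1\eta=\nu Z_2\eta$, we find
\[
\nu\,Z_2(t)(H_1\eta-H_2\eta)=i\nu'\,Z_2(t)\eta .
\]
At $t=0$ this says that $H_1\eta-H_2\eta=c\eta$, with $c=i\nu'(0)$ real. It follows that $i\nu'=c\nu$, so $\nu=e^{-ict}$.

We add $c/N$ to $v_2$, which changes neither the data nor the spaces $\cO_\tau$. Then $Z_1(t)=Z_2(t)$ for small $t\ge0$. Both sides extend holomorphically to the lower half-plane, so they agree for all real $t$. Consequently, the map $e^{-itH_1}\xi\mapsto e^{-itH_2}\xi$, for $\xi\in\fh^\mu$ and $t\in\R$, preserves inner products. By \eqref{cyclic}, it extends to the required unitary operator.
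\end{proof}

The next lemma adapts the boundary control method \cite{BK,KKL} to the space of unordered configurations.

\begin{lemma}\label{l:geometry}
There is an isometry $\Phi:M_1\to M_2$ that is the identity on $U$ and identifies $V_1$ with $V_2$ almost everywhere.
\end{lemma}

\begin{proof}
The distance on $M_i^N/S_N$ is $\delta_i(X,Y)=\min_\pi d_i(X,\pi Y)$. We use the following fact. If the distance $\delta$ to a closed subset of a complete manifold has $\delta^2$ differentiable at $Y$, then the nearest point of the subset is $\exp_Y(-\frac12\nabla\delta^2)$. This holds because $\delta$ is $1$-Lipschitz and decreases at unit rate along a minimizing geodesic to the subset. Lipschitz functions are differentiable almost everywhere, so the function $\delta_i(X,\cdot)$ on $U^N$ determines the orbit of $X$.

Let $\cU$ be as in Lemma~\ref{l:propagator}. By \eqref{control}, for invariant open sets $\Omega^i\subset M_i^N$,
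\begin{equation}\label{spread}
\cU\cH_1^\mu(\Omega^1)=\cH_2^\mu(\Omega^2)\quad\Longrightarrow\quad\cU\cH_1^\mu(\Omega^1_r)=\cH_2^\mu(\Omega^2_r)\ \text{ for all }r>0.
\end{equation}
Apply this with both sets equal to the orbit of a small ball around $Y\in U^N$, and let its radius tend to zero. We find that $\cU$ intertwines multiplication by $\kappa(\delta_1(\cdot,Y))$ and by $\kappa(\delta_2(\cdot,Y))$, for every continuous $\kappa$ vanishing at infinity.

By the Stone--Weierstrass theorem, these functions generate the algebra of continuous functions on $M_i^N/S_N$ that vanish at infinity. This algebra acts faithfully on $\cH_i^\mu$. Hence $\cU$ induces an isomorphism of the two algebras. It is given by a homeomorphism $\mathbf F:M_1^N/S_N\to M_2^N/S_N$ with
\begin{equation}\label{F}
\delta_2(\mathbf FX,Y)=\delta_1(X,Y),\qquad Y\in U^N.
\end{equation}
It follows that $\cU\cH_1^\mu(\Omega)=\cH_2^\mu(\mathbf F\Omega)$ for every invariant open set $\Omega$. By \eqref{spread}, $\mathbf F(\Omega_r)$ and $(\mathbf F\Omega)_r$ agree up to a null set. Taking $\Omega$ to be the orbit of a shrinking ball, we conclude that $\mathbf F$ preserves distances.

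We claim that $x_1=\dots=x_N$ if and only if
\begin{equation}\label{diagonal}
\delta_i(X,Y)^2=\frac1N\sum_{j}\delta_i\big(X,(y_j,\dots,y_j)\big)^2\quad\text{for all }Y\in U^N.
\end{equation}
Indeed, the right side is the average over $\pi$ of $d_i(X,\pi Y)^2$, and the left side is the minimum. So \eqref{diagonal} holds exactly when $d_i(X,\pi Y)$ is independent of $\pi$. This is clear if the $x_j$ coincide. Conversely, transpositions show that $d_i(x_j,y)^2-d_i(x_l,y)^2$ is constant for $y\in U$, and the fact recalled above gives $x_j=x_l$.

By \eqref{F} and \eqref{diagonal}, $\mathbf F$ maps the diagonal onto the diagonal. It therefore defines a distance preserving bijection $\Phi:M_1\to M_2$, which is a smooth isometry by the Myers--Steenrod theorem. By \eqref{F}, $\Phi$ is the identity on $U$. Thus $(\Phi x_1,\dots,\Phi x_N)$ and $\mathbf FX$ have the same distances to all points of $U^N$, and so they lie in the same orbit.

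Identify the manifolds by $\Phi$. Then $\cU$ commutes with multiplication by invariant functions. Let $\omega$ be a small ball in $M^N$, with disjoint images under permutations, whose closure avoids the sets $\mathcal N$ of both systems. On $L^2(\omega;\C^{m_\mu})$, the operator $\cU$ is multiplication by a unitary matrix function $u$. For $\psi\in C_0^\infty(\omega;\C^{m_\mu})$ we have $H_2(u\psi)=uH_1\psi$. Elliptic regularity gives $u\in H^2_{\rm loc}$, and then
\[
\nabla u\cdot\nabla\psi+\big(\tfrac12\Delta u+(V_1-V_2)u\big)\psi=0.
\]
Since $\psi$ is arbitrary, $\nabla u=0$, and hence $V_1=V_2$ almost everywhere in $\omega$. Such balls cover $M^N$ up to a null set.
\end{proof}

It remains to recover the state and the detector.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas~\ref{l:propagator} and~\ref{l:geometry}, we may assume that $N_1=N_2$, $(M_1,g_1)=(M_2,g_2)$ and $H_1=H_2=H$.

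Let $\mu$ be any sector, and put $\Theta=\Gamma_1^\mu-c_0\Gamma_2^\mu$. Let $\eta,\eta',\zeta\in\fh^\mu$ with $\eta\ne0$. Take the pair \eqref{rankone} with $S=|\eta\rangle\langle\eta'|$, evolve it for a time $t$, and multiply on the left by $|\zeta\rangle\langle\eta|$. Comparing expectations at time $s$ gives
\[
\langle\eta,e^{itH}\eta\rangle\,\big\langle e^{i(s+t)H}\eta',\,\Theta\,e^{isH}\zeta\big\rangle=0,\qquad 0\le s,t<T/2.
\]
The first factor is nonzero for small $t$. Applying \eqref{cyclic} in $t$, we obtain $\Theta e^{isH}\zeta=0$. Applying it in $s$, we obtain $\Theta=0$. Since $c_0$ does not depend on $\mu$, we have $\Gamma_1=c_0\Gamma_2$. Both states have trace one, so $\Gamma_1=\Gamma_2$.

The two systems now differ at most in their detectors. Hence $\mathcal S_1$ with the detector $\chi_1-\chi_2$ has the same measurement map as $\mathcal S_1$ with the detector $0$. If $\chi_1-\chi_2$ were not constant, this pair would contradict the first assertion of Lemma~\ref{l:propagator}. So $\chi_1-\chi_2$ is constant, and \eqref{measurement} shows that the constant is zero.
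\end{proof}

\appendix
\section{}\label{appendix}

In this appendix we describe what the data determine when there is no interaction. Let $w=0$, let $\chi$ be nonconstant, and suppose that (A3) holds for one particle. Let $\gamma$ be the one-particle marginal of $\Gamma$, normalized to have trace one.

The propagator is then a tensor power of the one-particle propagator. Hence $\Lambda$ coincides with the measurement map of the one-particle system $(M,g,1,v,0,\gamma,N\chi)$. By Theorem~\ref{main}, the data determine $(M,g)$, $v$ up to a constant, $\gamma$ and $N\chi$, and they contain no further information.

For example, let $e_1,\dots,e_4\in L^2(M)$ be orthonormal. The two fermionic states
\[
2^{-1/2}(e_1\wedge e_2\pm e_3\wedge e_4)
\]
are orthogonal and have the same marginal, so no probe distinguishes them when $w=0$. By Theorem~\ref{main}, they are distinguished as soon as the interaction satisfies Condition~\ref{condition}, however weak it is.

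\begin{thebibliography}{99}

\bibitem{BP} K. Beauchard and E. Pozzoli, Small-time approximate controllability of bilinear Schr\"odinger equations and diffeomorphisms, preprint, 2024.

\bibitem{BK} M. Belishev and Y. Kurylev, To the reconstruction of a Riemannian manifold via its spectral data (BC-method), \emph{Comm. Partial Differential Equations} 17 (1992), 767--804.

\bibitem{BM} D. Burgarth and K. Maruyama, Indirect Hamiltonian identification through a small gateway, \emph{New J. Phys.} 11 (2009), 103019.

\bibitem{CCH} S. Chen, J. Cotler and H.-Y. Huang, Quantum probe tomography, preprint, 2025.

\bibitem{EW} V. Enss and R. Weder, The geometrical approach to multidimensional inverse scattering, \emph{J. Math. Phys.} 36 (1995), 3902--3921.

\bibitem{FLLS} S. Fournais, J. Lampart, M. Lewin and T. {\O}stergaard S{\o}rensen, Coulomb potentials and Taylor expansions in time-dependent density-functional theory, \emph{Phys. Rev. A} 93 (2016), 062510.

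\bibitem{HLOS} T. Helin, M. Lassas, L. Oksanen and T. Saksala, Correlation based passive imaging with a white noise source, \emph{J. Math. Pures Appl.} 116 (2018), 132--160.

\bibitem{KKL} A. Katchalov, Y. Kurylev and M. Lassas, \emph{Inverse Boundary Spectral Problems}, Chapman \& Hall/CRC, 2001.

\bibitem{Kato} T. Kato, Fundamental properties of Hamiltonian operators of Schr\"odinger type, \emph{Trans. Amer. Math. Soc.} 70 (1951), 195--211.

\bibitem{KLU} Y. Kurylev, M. Lassas and G. Uhlmann, Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations, \emph{Invent. Math.} 212 (2018), 781--857.

\bibitem{LNOS} M. Lassas, M. Nursultanov, L. Oksanen and J. C. Schotland, Quantum field theory and inverse problems: Imaging with entangled photons, arXiv:2506.03653.

\bibitem{LO} M. Lassas and L. Oksanen, Inverse problem for the Riemannian wave equation with Dirichlet data and Neumann data on disjoint sets, \emph{Duke Math. J.} 163 (2014), 1071--1103.

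\bibitem{LL} C. Laurent and M. L\'eautaud, Quantitative unique continuation for operators with partially analytic coefficients. Application to approximate control for waves, \emph{J. Eur. Math. Soc.} 21 (2019), 957--1069.

\bibitem{LLO1} A. B. Lauritsen, M. Lewin and J. Oldenburg, The inverse problem of time-dependent density functional theory on the torus, arXiv:2609.08984.

\bibitem{LLO2} A. B. Lauritsen, M. Lewin and J. Oldenburg, Sobolev theory for the inverse problem of time-dependent density functional theory on the torus, arXiv:2611.22942.

\bibitem{LMRT} C. Le Bris, M. Mirrahimi, H. Rabitz and G. Turinici, Hamiltonian identification for quantum systems: well-posedness and numerical approaches, \emph{ESAIM Control Optim. Calc. Var.} 13 (2007), 378--395.

\bibitem{MKWH} T. W. Mossberg, R. Kachru, E. Whittaker and S. R. Hartmann, Temporally recurrent spatial ordering of atomic population in gases: grating echoes, \emph{Phys. Rev. Lett.} 43 (1979), 851.

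\bibitem{RG} E. Runge and E. K. U. Gross, Density-functional theory for time-dependent systems, \emph{Phys. Rev. Lett.} 52 (1984), 997--1000.

\bibitem{Si} A. Sikora, Riesz transform, Gaussian bounds and the method of wave equation, \emph{Math. Z.} 247 (2004), 643--662.

\bibitem{Ta} D. Tataru, Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem, \emph{Comm. Partial Differential Equations} 20 (1995), 855--884.

\bibitem{ZWYMC} X. Zheng, F. Wang, C. Y. Yam, Y. Mo and G. Chen, Time-dependent density-functional theory for open systems, \emph{Phys. Rev. B} 75 (2007), 195127.

\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, Graduate Studies in Mathematics 138, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
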